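\documentclass[reqno]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\KL}{KL}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\one}{\mathbf{1}}

\renewcommand{\thesubsection}{\thesection\Alph{subsection}}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{notn}[equation]{Notation}
\newcommand{\step}[2]{\par\medskip\noindent\emph{Step #1. #2}\ }

\title{Kazhdan groups, cocycles and rigid factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every measurable cocycle from an ergodic probability-preserving action of a Kazhdan group to a countable group comes, modulo a finite subgroup, from a canonical factor of the action. This factor is rigid, in the sense that its ergodic self-joinings near the diagonal are distal extensions of it. Nothing further is assumed about the action, the target or the cocycle. As a consequence, Popa's cocycle superrigidity theorem for Bernoulli shifts extends, modulo finite groups, to every process with trivial tail and to large classes of algebraic actions.
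\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Superrigidity theorems for cocycles usually assume a great deal about either the target group or the action. This paper describes what remains true when both are arbitrary. Suppose a Kazhdan group~$\Gamma$ acts ergodically on a probability space~$X$, and $\alpha\colon\Gamma\times X\to\Lambda$ is a measurable cocycle into any countable group. We prove:
\begin{enumerate}
\item Modulo a finite subgroup of~$\Lambda$, the cocycle~$\alpha$ is cohomologous to one that is defined on a canonical factor of~$X$, which we call its \emph{core}. The core is \emph{quasi-rigid}: each of its ergodic self-joinings that is close enough to the diagonal is a distal extension of both coordinates (see~\ref{Core}). So if $X$ has no nontrivial quasi-rigid factor, then $\alpha$ is cohomologous to a homomorphism, modulo a finite group.
\item If $X$ is a stationary process indexed by~$\Gamma$, then the core is measurable with respect to the tail $\sigma$-algebra (see~\ref{Tail}). Hence every process with trivial tail is cocycle superrigid modulo finite groups. This includes all invariant determinantal processes, and all extremal Gibbs measures that are invariant.
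\item If $\Gamma$ acts by automorphisms of a compact abelian group, then the core lives on a quotient group that satisfies a weak form of relative property~(T) (see~\ref{Algebraic}).
\end{enumerate}
(All acting groups are countable, and all actions on probability spaces preserve the measure. No integrability is required of any cocycle.) We also deduce orbit equivalence superrigidity (see~\ref{OE}), and a version for non-ergodic actions (see~\ref{NonErg}).

Our motivation is the gap between two theorems. Zimmer's theorem \cite{Z2}, in the form given by Fisher and Margulis \cite{FM} and extended to non-ergodic actions by Fisher, Morris and Whyte \cite[Thms.~4.4 and~4.5]{FMW}, applies to every action of a higher-rank lattice. It says that an integrable cocycle is cohomologous to a homomorphism, modulo a compact group, but the target must be algebraic. Popa's theorem \cite{Po} allows every countable target, but the action must be weakly mixing and malleable, or have a weakly mixing extension that is. Arbitrary countable targets have since been treated for other special actions of Kazhdan groups, such as profinite ones \cite{I2} and coinduced ones \cite{Dr}. The closest result for general actions is Furman's \cite{F1,F2}: for a higher-rank lattice, a cocycle \emph{that comes from a measure equivalence} is essentially defined on a point or on a homogeneous space. Furman also suggested that canonical quotients of this kind should exist more generally \cite[\S1]{F2}. Theorem~\ref{Core} constructs one for every cocycle of a Kazhdan group into a countable group.

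The proof starts from Popa's observation that property~(T) makes a cohomology class insensitive to small deformations of the action. Malleability allows him to reach the product joining by composing finitely many small deformations. In general one has to compose infinitely many, and the transfer functions could escape to infinity in~$\Lambda$. The main new ingredient is an entropy estimate showing that they do not (see~\ref{NoEscape}).

For malleable actions, Popa's theorem says more than ours: it has no finite error, it allows certain Polish targets, and it needs only relative property~(T). In our generality the finite error is unavoidable (see~\ref{FiniteNeeded}). We do not classify the possible cores. In particular, we do not know whether they must be of homogeneous origin when $\Gamma$ is a higher-rank lattice.

\section{Some lemmas on factors and cocycles}

This section fixes notation and collects the tools we need. The material is standard, except perhaps for the formulation of Lemma~\ref{FromFunction}.

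\begin{notn}\
\begin{itemize}
\item $\Gamma$ is a countably infinite group with property~(T), and $\Lambda$ is a countable group.
\item $p$ is a symmetric probability measure on~$\Gamma$ whose support~$S$ is a finite generating set, with $p(e)\ge 1/2$. By property~(T) \cite{BHV}, we may fix $\rho\in(0,1)$ such that $\|\pi(p)\|\le\rho$ for every unitary representation~$\pi$ with no nonzero invariant vector.
\item A \emph{system} is a standard probability space with a measure-preserving action of~$\Gamma$. It need not be ergodic. Its measure is always called~$\mu$.
\item Factors are identified with invariant $\sigma$-algebras modulo null sets, so we may write $V\subset W$, $V\cap W$ and $V\vee W$.
\item $Z\times_W Z'$ is the relatively independent joining over a common factor~$W$. The two coordinates of $Z\times_W Z$ are called $Z_1$ and~$Z_2$. Note that $Z_1\cap Z_2=W$.
\end{itemize}
\end{notn}

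\subsection{Weakly mixing and distal extensions}

\begin{defn}
A factor~$W$ of a system~$Z$ is \emph{closed} if every invariant function on $Z\times_W Z$ is $W$-measurable. In other words, $Z$ is a weakly mixing extension of~$W$.
\end{defn}

We need the Furstenberg--Zimmer theory \cite{Fb,Z1} without an ergodicity assumption. See \cite[\S8]{EHK} or \cite[Chap.~3]{KL} for that setting.

\begin{thm}[Furstenberg, Zimmer]\label{FZ}
Let $W$ be a factor of~$Z$. The closed span of the finitely generated, invariant $L^\infty(W)$-submodules of $L^2(Z)$ is $L^2(W^+)$, for some factor $W^+\supset W$. The following are equivalent:
\begin{enumerate}
\item $W$ is closed in~$Z$;
\item $W^+=W$;
\item for every extension~$W'$ of~$W$, every invariant function on $Z\times_W W'$ is $W'$-measurable.
\end{enumerate}
\end{thm}

\begin{defn}
For a factor~$V$ of~$Z$, let $V_0=V$ and $V_{\eta+1}=V_\eta^+$, and take joins at limit ordinals. This tower stabilizes at a factor $\cl_Z(V)$. We say $Z$ is a \emph{distal} extension of~$V$ if $\cl_Z(V)=Z$.
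\end{defn}

\begin{cor}\label{Closure}\
\begin{enumerate}
\item If $W$ is closed in~$Z$, and $W'$ is an extension of~$W$, then $W'$ is closed in $Z\times_W W'$.
\item If $V$ is closed in~$W$, and $W$ is closed in~$Z$, then $V$ is closed in~$Z$.
\item $\cl_Z(V)$ is the smallest closed factor of~$Z$ that contains~$V$. Hence, any intersection of closed factors is closed.
\item If $V\subset Z'\subset Z$, then $\cl_{Z'}(V)=\cl_Z(V)\cap Z'$. Hence, if $W$ is closed in~$Z$, then $W\cap Z'$ is closed in~$Z'$.
\end{enumerate}
\end{cor}

\begin{proof}
For~(1), apply \ref{FZ}(3) twice to $Z\times_W Z\times_W W'$. If $V\subset W$, then a finitely generated invariant module over~$V$ generates one over~$W$, so $V^+\subset W^+$. This gives (2) and~(3).

For~(4), note that $\cl_{Z'}(V)\subset\cl_Z(V)$, so we may assume $V$ is closed in~$Z'$. It suffices to show that each term $V_\eta$ of the tower in~$Z$ is independent of~$Z'$ over~$V$. If this holds for~$\eta$, then $V_\eta$ is closed in $Z'\vee V_\eta$, by~(1). So the conditional expectation onto $Z'\vee V_\eta$ maps every finitely generated invariant module over~$V_\eta$ into $L^2(V_\eta)$. Thus $V_{\eta+1}$ is independent of $Z'\vee V_\eta$ over~$V_\eta$, and hence of~$Z'$ over~$V$. Independence passes to increasing joins.
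\end{proof}

\subsection{Descent of cocycles}

A \emph{cocycle} on~$Z$ is a measurable map $\alpha\colon\Gamma\times Z\to\Lambda$ with $\alpha(gh,z)=\alpha(g,hz)\,\alpha(h,z)$ almost everywhere. We regard it also as a cocycle on every extension of~$Z$.

\begin{defn}
Suppose $W$ is a factor of~$Z$, and $\alpha$ and~$\beta$ are cohomologous cocycles on~$Z$, so that there is a measurable $\phi\colon Z\to\Lambda$ with
\begin{equation}\label{Coho}
\alpha(g,z)=\phi(gz)\,\beta(g,z)\,\phi(z)^{-1}.
\end{equation}
\begin{enumerate}
\item If $\beta$ is $W$-measurable, we say $\alpha$ \emph{descends} to~$W$, with \emph{transfer function}~$\phi$.
\item If $\beta$ takes values in the normalizer $N(F)$ of a finite subgroup~$F$ of~$\Lambda$, and the induced cocycle $\bar\beta$ into $N(F)/F$ is $W$-measurable, we say $\alpha$ descends to~$W$ \emph{modulo a finite group}.
\end{enumerate}
A system is \emph{almost cocycle superrigid} if every cocycle into every countable group descends to the trivial factor modulo a finite group. In this case $\bar\beta$ is a homomorphism.
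\end{defn}

The following is well known (cf.\ \cite{Po,F2,I2}).

\begin{lem}\label{Local}
Let $\delta_0=(1-\rho)^2/8$, and let $\beta_1$ and~$\beta_2$ be cocycles from an ergodic system~$Z$ to~$\Lambda$. If $\mu\{\,z\mid\beta_1(s,z)\ne\beta_2(s,z)\,\}<\delta_0$ for each $s\in S$, then $\beta_1$ is cohomologous to~$\beta_2$.
\end{lem}

\begin{proof}
Let $\Gamma$ act on $Z\times\Lambda$ by $g(z,\lambda)=\bigl(gz,\beta_1(g,z)\lambda\beta_2(g,z)^{-1}\bigr)$. Each $s\in S$ moves the indicator function of $Z\times\{e\}$ by less than $(1-\rho)/2$ in~$L^2$. So this function is at distance less than $1/2$ from an invariant real function~$\xi$. The invariant set $\{\xi>1/2\}$ therefore differs from $Z\times\{e\}$ by a set of measure less than~$1$. By ergodicity, its fibers over~$Z$ have constant cardinality, which must be~$1$. It is thus the graph of a function~$\phi$, and invariance says that $\beta_1(g,z)=\phi(gz)\beta_2(g,z)\phi(z)^{-1}$.
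\end{proof}

\begin{notn}
Let $\alpha$ be a cocycle on~$Z$. Give $Z\times\Lambda$ the product of~$\mu$ with counting measure, and the commuting actions
\[ g(z,\lambda)\lambda'=\bigl(gz,\alpha(g,z)\lambda\lambda'\bigr)\qquad(g\in\Gamma,\ \lambda'\in\Lambda). \]
Write $\one_e$ for the indicator function of $Z\times\{e\}$. If $\alpha$ descends to~$W$ with transfer function~$\phi$, let
\[ \Hi(W,\phi)=\bigl\{\,f\in L^2(Z\times\Lambda)\bigm| z\mapsto f\bigl(z,\phi(z)\lambda\bigr)\text{ is $W$-measurable, for all }\lambda\,\bigr\}. \]
By \eqref{Coho}, this closed subspace is invariant under $\Gamma$ and~$\Lambda$. The orthogonal projection onto it is
\begin{equation}\label{Proj}
(Pf)(z,\lambda)=\int f\bigl(z',\phi(z')\phi(z)^{-1}\lambda\bigr)\,d\mu^W_z(z'),
\end{equation}
where $\mu_z^W$ is the conditional measure on the fiber of $Z\to W$ through~$z$.
\end{notn}

The next lemma is a variant of the Cocycle Reduction Lemma \cite[Lem.~5.2.11]{Z2}.

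\begin{lem}\label{FromFunction}
Let
\begin{itemize}
\item $\alpha$ be a cocycle on an ergodic system~$X$, and
\item $f$ be a nonzero element of $L^2(X\times\Lambda)$.
\end{itemize}
Then there is a factor~$V$ of~$X$, such that:
\begin{enumerate}
\item $\alpha$ descends to~$V$ modulo a finite group, and
\item if $\alpha$ descends to a factor~$W$ of an extension of~$X$, with transfer function~$\phi$, and $f\in\Hi(W,\phi)$, then $V\subset W$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $B$ be the set of nonzero elements of $\ell^2(\Lambda)^\Gamma$, with the commuting actions $(g'b\lambda')(g,\lambda)=b(gg',\lambda'\lambda)$. For $\omega\in X\times\Lambda$, define
\[ \Theta(\omega)(g,\lambda)=f(g\omega\lambda). \]
This map is equivariant for both groups. By ergodicity, it takes values in~$B$ almost everywhere.

Enumerate~$\Gamma$. For $b\in B$, take the first~$g$ with $b(g,\cdot)\neq0$, and let $M(b)$ be the finite set on which $|b(g,\cdot)|$ is largest. Then $M(b\lambda)=\lambda^{-1}M(b)$. So stabilizers in~$\Lambda$ are finite, and the Borel set $\{\,b\mid e\in M(b)\,\}$ meets each $\Lambda$-orbit in a nonempty finite set. In particular, the $\Lambda$-orbits have a Borel transversal.

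By ergodicity, the stabilizer of $\Theta(x,e)$ is conjugate to a fixed finite group~$F$ for almost every~$x$. Choose the transversal so that its points in these orbits have stabilizer exactly~$F$. Let $b(x)$ be the point of the transversal in the orbit of $\Theta(x,e)$, and choose a measurable $\psi\colon X\to\Lambda$ with $\Theta\bigl(x,\psi(x)\bigr)=b(x)$. The cocycle $\beta(g,x)=\psi(gx)^{-1}\alpha(g,x)\psi(x)$ satisfies
\[ g\,b(x)=b(gx)\,\beta(g,x). \]
Both $g\,b(x)$ and $b(gx)$ have stabilizer~$F$, so $\beta(g,x)\in N(F)$. The same equation shows that $g$ and $b(x)$ determine both $b(gx)$ and the coset $F\beta(g,x)$. Hence $b$ generates a factor~$V$ that satisfies~(1).

In the situation of~(2), all translates of~$f$ lie in $\Hi(W,\phi)$. So $\Theta\bigl(x,\phi(z)\bigr)$ is a $W$-measurable function of~$z$, where $x$ is the image of~$z$ in~$X$. Its $\Lambda$-orbit determines~$b(x)$, so $V\subset W$.
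\end{proof}

\section{An entropy estimate for transfer functions}

This section shows that a transfer function cannot be spread thinly over~$\Lambda$ along the fibers of a weakly mixing extension. The idea is to follow~$\alpha$ along a random walk. For a suitable~$n$, the values at all of the times $n,2n,\dots,kn$ carry little more entropy than the value at time~$kn$ alone. A thinly spread transfer function would add much entropy to the former, and almost none to the latter. The growth rate~$h$ below is modeled on Avez entropy \cite{Av}, and \eqref{Collision} is the usual bound for a walk confined to a small subset of an expander \cite{AKS}.

\begin{thm}\label{NoEscape}
Let $\alpha$ be a cocycle on an ergodic system~$X$. There exists $\epsilon>0$ with the following property. If
\begin{itemize}
\item $Z$ is any extension of~$X$,
\item $W$ is a closed factor of~$Z$, and
\item $\alpha$ descends to~$W$, with transfer function~$\phi$,
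\end{itemize}
then the set $C=\{\,(z,z')\mid\phi(z)=\phi(z')\,\}$ has measure at least~$\epsilon$ in $Z\times_W Z$.
\end{thm}

\begin{proof}
We write $H$, $I$ and $\KL$ for Shannon entropy, mutual information and relative entropy. Let $c=\log(1/\rho)$.

\step{1}{A walk along which $\alpha$ is bounded.}
Choose a finite symmetric set $L_0\subset\Lambda$, containing~$e$, so large that the function
\[ t(x)=p\{\,s\mid\alpha(s,x)\notin L_0\,\} \]
has integral at most $c/16$. Let $p_x$ be obtained from~$p$ by moving the mass of these elements~$s$ to~$e$. Since $p(e)\ge1/2$, we have
\[ \KL(p_x\,\|\,p)=p_x(e)\log\frac{p_x(e)}{p(e)}\le 2t(x). \]
Also $p_{sx}(s^{-1})=p_x(s)$. So, on any extension~$Z$ of~$X$, the Markov chain that moves from~$z$ to~$sz$ with probability $p_z(s)$ preserves~$\mu$.

For $\bs=(s_1,\dots,s_N)\in S^N$, let $g_j=s_j\cdots s_1$, with $g_0=e$. We use two measures on $Z\times S^N$. One is $\bP=\mu\times p^N$. Under the other,~$\bQ$, the point~$z$ has law~$\mu$, and each $s_j$ in turn is drawn from $p_{g_{j-1}z}$. By stationarity and the chain rule,
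\begin{equation}\label{KLbound}
\KL(\bQ\,\|\,\bP)\le Nc/8 .
\end{equation}
All entropies below are taken with respect to~$\bQ$. Under~$\bQ$, every increment $\alpha(s_j,g_{j-1}z)$ lies in~$L_0$.

\step{2}{The choice of~$\epsilon$.}
Let
\[ a_N=H\bigl(\alpha(g_N,z)\bigm|s_1,\dots,s_N\bigr)\le N\log|L_0| . \]
These numbers do not depend on the extension~$Z$. They are subadditive, by the cocycle identity and stationarity. Let $h=\inf_N a_N/N$, and fix~$n$ with
\begin{equation}\label{ChooseN}
a_n\le nh+nc/4 .
\end{equation}
We will prove the theorem with $\epsilon=\rho^{n/2}-\rho^n$.

\step{3}{We may assume $Z\times_W Z$ is ergodic.}
Since $W$ is closed, the systems $W$, $Z$ and $Z\times_W Z$ have the same invariant functions. So if $\mu=\int\mu_\omega\,d\omega$ is the ergodic decomposition of~$Z$, then $\int\mu_\omega\times_W\mu_\omega\,d\omega$ is that of $Z\times_W Z$. Almost every $(Z,\mu_\omega)$ is an extension of~$X$, because $X$ is ergodic. It therefore suffices to treat each component and integrate.

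\medskip
Let $\kappa$ be the measure of~$C$, and let $\theta=\rho^n+\kappa$. Write $w$ for the image of~$z$ in~$W$, and let $\beta$ be as in \eqref{Coho}. Fix a finite set $L\subset\Lambda$, and let $\tau=\mu\{\phi\notin L\}$. For $N=kn$, define
\[ \bA=\bigl(\alpha(g_n,z),\alpha(g_{2n},z),\dots,\alpha(g_{kn},z)\bigr)\quad\text{and}\quad A=\alpha(g_N,z). \]
Below, $O(1)$ denotes a quantity that may depend on~$L$, but is bounded independently of~$k$.

\step{4}{An upper bound for $H(\bA\mid\bs,w)$.}
The sequence~$\bA$ is determined by its $k$ successive quotients, so stationarity gives $H(\bA\mid\bs)\le ka_n$. Since $A$ is a function of~$\bA$, we have
\[ I(\bA;w\mid\bs)\ge I(A;w\mid\bs)=a_N-H(A\mid\bs,w)\ge Nh-H(A\mid\bs,w). \]
Now $A=\phi(g_Nz)\,\beta(g_N,w)\,\phi(z)^{-1}$. With probability at least $1-2\tau$, both $\phi(z)$ and $\phi(g_Nz)$ lie in~$L$, and then $\bs$ and~$w$ leave at most $|L|^2$ possibilities for~$A$. In any case there are at most $|L_0|^N$ possibilities. Hence $H(A\mid\bs,w)\le 2\tau N\log|L_0|+O(1)$. Using \eqref{ChooseN}, we conclude that
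\begin{equation}\label{Upper}
H(\bA\mid\bs,w)=H(\bA\mid\bs)-I(\bA;w\mid\bs)\le\frac{Nc}{4}+2\tau N\log|L_0|+O(1).
\end{equation}

\step{5}{A lower bound for $H(\bA\mid\bs,w)$.}
Define
\[ \Psi(z,\bs)=\begin{cases}\bigl(\bA,\phi(z)\bigr)&\text{if }\phi(z)\in L,\\ *&\text{otherwise.}\end{cases} \]
Let $r_0(\cdot)$ and $r(\cdot)$ be the conditional laws of~$\Psi$ given $(\bs,w)$, under $\bP$ and~$\bQ$ respectively. We choose versions that are probability vectors for every $(\bs,w)$.

Under~$\bP$, the variables $z$ and~$\bs$ are independent. Therefore $\bE_{\bP}\sum_{\psi\ne*}r_0(\psi)^2$ is the probability that $\Psi(z,\bs)=\Psi(z',\bs)\ne*$, when $(z,z')$ is drawn from $Z\times_W Z$ and $\bs$ is drawn independently from~$p^N$. Because
\[ \phi(g_{jn}z)=\alpha(g_{jn},z)\,\phi(z)\,\beta(g_{jn},w)^{-1}, \]
this event implies that $g_{jn}(z,z')\in C$ for $0\le j\le k$. Let $M$ be the averaging operator of~$p$ on $L^2(Z\times_W Z)$. By Step~3, $M^n$ is within $\rho^n$ of the projection onto the constants, so $\|\one_CM^n\one_C\|\le\theta$. Thus
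\begin{equation}\label{Collision}
\bE_{\bP}\sum_{\psi\ne*}r_0(\psi)^2\le\bigl\langle(\one_CM^n\one_C)^k\one_C,\one_C\bigr\rangle\le\theta^k .
\end{equation}

To pass from $\bP$ to~$\bQ$, let $U=r(\Psi)^{1/2}$ if $\Psi\neq*$, and $U=\theta^{k/2}$ if $\Psi=*$. The Cauchy--Schwarz inequality and \eqref{Collision} give
\[ \bE_{\bP}U\le\bE_{\bP}\sum_{\psi\ne*}r_0(\psi)\,r(\psi)^{1/2}+\theta^{k/2}\le2\theta^{k/2}. \]
Jensen's inequality gives $\bE_{\bQ}\log U\le\log\bE_{\bP}U+\KL(\bQ\,\|\,\bP)$. On the other hand, the definition of~$U$ implies
\[ -2\,\bE_{\bQ}\log U\le H(\Psi\mid\bs,w)+\tau k\log(1/\theta). \]
Finally, $H(\Psi\mid\bs,w)\le H(\bA\mid\bs,w)+\log(|L|+1)$. Combining these facts with \eqref{KLbound}, we obtain
\begin{equation}\label{Lower}
H(\bA\mid\bs,w)\ge(1-\tau)\,k\log(1/\theta)-\frac{Nc}{4}-O(1).
\end{equation}

\step{6}{Conclusion.}
Compare \eqref{Upper} with \eqref{Lower}, divide by~$k$, and let $k\to\infty$. This yields
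\[ (1-\tau)\log(1/\theta)\le nc/2+2\tau n\log|L_0| . \]
Letting $L$ increase to~$\Lambda$, we get $\theta\ge\rho^{n/2}$. That is, $\kappa\ge\epsilon$.
\end{proof}

Because $\epsilon$ does not depend on~$Z$, the theorem controls arbitrarily long products of the projections \eqref{Proj}.

\begin{cor}\label{Intersect}
Let
\begin{itemize}
\item $X$, $\alpha$ and~$\epsilon$ be as in Theorem~\ref{NoEscape},
\item $W_1,W_2,\ldots$ be closed factors of an extension~$Z$ of~$X$, such that $\alpha$ descends to each~$W_i$, with transfer function~$\phi_i$, and
\item $P$ be the orthogonal projection onto $\bigcap_i\Hi(W_i,\phi_i)$.
\end{itemize}
Then $\|P\one_e\|^2\ge\epsilon$.
\end{cor}

\begin{proof}
Let $P_i$ be the projection onto $\Hi(W_i,\phi_i)$. We first show that
\begin{equation}\label{Word}
\|P_{i_1}\cdots P_{i_k}\one_e\|^2\ge\epsilon\quad\text{for all }i_1,\dots,i_k .
\end{equation}
Draw $z_0$ from~$\mu$, and draw each~$z_j$ from the conditional measure on the fiber of $Z\to W_{i_j}$ through~$z_{j-1}$. The law of $(z_0,\dots,z_j)$ defines a system $Z^{(j)}=Z^{(j-1)}\times_{W_{i_j}}Z$. By \ref{Closure}(1) and \ref{Closure}(2), the factor $Z^{(0)}$ is closed in~$Z^{(k)}$. For $\mathbf z=(z_0,\dots,z_k)$, let
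\[ \psi(\mathbf z)=\psi_k\cdots\psi_1,\quad\text{where }\psi_j=\phi_{i_j}(z_j)\,\phi_{i_j}(z_{j-1})^{-1}. \]
The points $z_{j-1}$ and~$z_j$ have the same image in~$W_{i_j}$, so \eqref{Coho} implies
\[ \alpha(g,z_k)=\psi(g\mathbf z)\,\alpha(g,z_0)\,\psi(\mathbf z)^{-1}. \]
Regard $Z^{(k)}$ as an extension of~$X$ by means of the \emph{last} coordinate. Then $\alpha$ descends to the closed factor~$Z^{(0)}$, with transfer function~$\psi$. By \eqref{Proj},
\[ (P_{i_1}\cdots P_{i_k}\one_e)(z_0,\lambda)=\operatorname{Prob}(\psi=\lambda^{-1}\mid z_0). \]
The squared norm of this function is the probability that two paths, independent given~$z_0$, have the same value of~$\psi$. So \eqref{Word} follows from Theorem~\ref{NoEscape}.

The powers of the positive contraction $P_1P_2\cdots P_m\cdots P_2P_1$ converge strongly to the projection onto $\bigcap_{i\le m}\Hi(W_i,\phi_i)$. As $m\to\infty$, these projections converge strongly to~$P$. The bound \eqref{Word} survives both limits.
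\end{proof}

\section{The core of a cocycle}

This section uses Corollary~\ref{Intersect} to prove the main theorem.

\begin{defn}\label{QR}
An ergodic system~$Y$ is \emph{quasi-rigid} if there are a finite measurable partition~$\Pa$ of~$Y$ and some $\delta>0$ with the following property. If $J=Y_1\vee Y_2$ is an ergodic self-joining of~$Y$, in which the two coordinates lie in different pieces of~$\Pa$ with probability less than~$\delta$, then $J$ is a distal extension of both $Y_1$ and~$Y_2$.
\end{defn}

The name refers to actions that are rigid in Popa's sense of relative property~(T), such as that of $\mathrm{SL}_3(\mathbb Z)$ on~$\mathbb T^3$. For these, the diagonal is isolated among the ergodic self-joinings (cf.\ \cite{I1}).

\begin{thm}\label{Core}
Let
\begin{itemize}
\item $\Gamma$ be a countably infinite group with property~\textup{(T)},
\item $X$ be an ergodic $\Gamma$-system,
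\item $\Lambda$ be any countable group, and
\item $\alpha\colon\Gamma\times X\to\Lambda$ be any measurable cocycle.
\end{itemize}
Then there is a closed factor~$Y$ of~$X$, such that:
\begin{enumerate}
\item $\alpha$ descends to~$Y$ modulo a finite group,
\item if $\alpha$ descends, modulo a finite group, to a factor~$V$ of an extension~$Z$ of~$X$, then $Y\subset\cl_Z(V)$, and
\item $Y$ is quasi-rigid.
\end{enumerate}
\end{thm}

Conditions (1) and~(2) determine~$Y$. We call it the \emph{core} of~$\alpha$.

\begin{proof}
Say that $(Z,W)$ is a \emph{carrier} if $Z$ is an extension of~$X$, and $W$ is a closed factor of~$Z$ to which $\alpha$ descends. For example, $(X,X)$ is a carrier. Let
\[ Y=\bigcap_{\text{carriers }(Z,W)}(W\cap X). \]
This is closed in~$X$, by \ref{Closure}(3) and \ref{Closure}(4). Since $L^2(X)$ is separable, there are countably many carriers $(Z_j,W_j)$ with $Y=\bigcap_j(W_j\cap X)$. Let $\phi_j$ be corresponding transfer functions.

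\medskip
(1) For each~$j$, take copies $Z_{j,i}$ of~$Z_j$, indexed by $i\in\mathbb Z$. Let $Z$ be the relatively independent joining of all of these systems over~$X$. (It need not be ergodic.) Let $W_{j,i}$ be the closure in~$Z$ of the copy of~$W_j$ in~$Z_{j,i}$, and let $\phi_{j,i}$ be the copy of~$\phi_j$. By \ref{Closure}(4), we have $W_{j,i}\cap X=W_j\cap X$.

Let $f$ be the projection of~$\one_e$ onto $\bigcap_{j,i}\Hi(W_{j,i},\phi_{j,i})$. Corollary~\ref{Intersect} tells us that $f\ne0$. The shift $i\mapsto i+1$ defines an automorphism~$T$ of the system~$Z$. The map $T\times\mathrm{Id}$ fixes~$\one_e$ and permutes the spaces $\Hi(W_{j,i},\phi_{j,i})$, so it fixes~$f$. But $T$ is a Bernoulli shift on each fiber over~$X$, so $T$-invariant functions are $X$-measurable. Hence $f\in L^2(X\times\Lambda)$.

Lemma~\ref{FromFunction} now provides a factor~$V$ of~$X$, to which $\alpha$ descends modulo a finite group, and which is contained in every~$W_{j,i}$. Thus $V\subset Y$.

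\medskip
(2) We may assume $V$ is closed in~$Z$. Let $\beta\colon\Gamma\times Z\to N(F)$ be cohomologous to~$\alpha$, with $F$ finite and $\bar\beta$ measurable with respect to~$V$. Let $Z'=(Z\times_V Z)\times F$, with the uniform measure on~$F$ and the action
\[ g(z_1,z_2,\xi)=\bigl(gz_1,\ gz_2,\ \beta(g,z_1)\,\xi\,\beta(g,z_2)^{-1}\bigr). \]
The last entry lies in~$F$, because $\bar\beta(g,z_1)=\bar\beta(g,z_2)$. On~$Z'$, the coordinate~$\xi$ is a transfer function between $\beta(\cdot,z_1)$ and $\beta(\cdot,z_2)$. So, regarding $X$ as a factor of the first coordinate~$Z_1$, the pair $\bigl(Z',\cl_{Z'}(Z_2)\bigr)$ is a carrier. The second coordinate $Z_2$ is closed in $Z\times_V Z$, by \ref{Closure}(1). Therefore \ref{Closure}(4) gives
\[ Y\subset Z_1\cap\cl_{Z'}(Z_2)=Z_1\cap Z_2=V . \]

\medskip
(3) Let $\beta$ and $\bar\beta\colon\Gamma\times Y\to N(F)/F$ be given by~(1). Let $\delta=\delta_0/2$, with $\delta_0$ as in Lemma~\ref{Local}. Choose a finite partition~$\Pa$ of~$Y$, such that the functions $\bar\beta(s,\cdot)$, for $s\in S$, are constant on every piece, except possibly one piece of measure less than~$\delta$.

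Suppose $J=Y_1\vee Y_2$ is a joining as in Definition~\ref{QR}. By Lemma~\ref{Local}, the cocycles $\bar\beta(\cdot,y_2)$ and $\bar\beta(\cdot,y_1)$ are cohomologous on~$J$. Let $Z=X\times_{Y_2}J$, where $Y\subset X$ is identified with~$Y_2$. Lifting the transfer function from $N(F)/F$ to $N(F)$, we see that $\alpha$ descends to the factor~$Y_1$ of~$Z$, modulo a finite group. Hence $Y_2\subset\cl_Z(Y_1)$, by~(2). Then \ref{Closure}(4) implies $\cl_J(Y_1)=J$. The same argument applies with the coordinates interchanged.
\end{proof}

\begin{cor}\label{Dichotomy}
An ergodic system with no nontrivial quasi-rigid factor is almost cocycle superrigid.
\end{cor}

\section{Superrigidity without malleability}

This section locates the quasi-rigid factors of two kinds of systems, and then applies Corollary~\ref{Dichotomy}. Both arguments use the following observation.

\begin{lem}\label{Test}
Let
\begin{itemize}
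\item $Y$ be quasi-rigid, with $\Pa$ and~$\delta$ as in Definition~\ref{QR}, and
\item $W$ be a closed factor of an ergodic extension~$Z$ of~$Y$.
\end{itemize}
If the two coordinates of $Z\times_W Z$ lie in different pieces of~$\Pa$ with probability less than~$\delta$, then $Y\subset W$.
\end{lem}

\begin{proof}
The system $Z\times_W Z$ is ergodic, so its factor $Y_1\vee Y_2$ is a distal extension of~$Y_1$. By \ref{Closure}(1), $Z_1$ is a closed factor of $Z\times_W Z$. It contains~$Y_1$, so it contains~$Y_2$. Thus $Y_2\subset Z_1\cap Z_2=W$.
\end{proof}

\begin{thm}\label{Tail}
Let
\begin{itemize}
\item $\Sigma$ be a standard Borel space,
\item $X=\Sigma^\Gamma$, with an ergodic shift-invariant probability measure, and
\item $\mathcal T=\bigcap_K\sigma\bigl(x|_{\Gamma\smallsetminus K}\bigr)$ be the tail $\sigma$-algebra, where $K$ ranges over the finite subsets of~$\Gamma$.
\end{itemize}
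Then every quasi-rigid factor of~$X$ is contained in~$\mathcal T$. Hence, every cocycle from~$X$ to a countable group descends to~$\mathcal T$ modulo a finite group.
\end{thm}

\begin{proof}
Let $Y$ be a quasi-rigid factor, with $\Pa$ and~$\delta$ as in Definition~\ref{QR}. Choose a partition~$\Pa'$ that depends only on the coordinates in a finite set~$K_0$, and agrees with~$\Pa$ off a set of measure less than $\delta/3$. Choose $t\in(0,1)$ with $t|K_0|<\delta/3$. Let $R$ be a random subset of~$\Gamma$, independent of~$x$, that contains each element independently with probability~$t$. The system~$Z$ of pairs $(x,R)$ is ergodic.

For finite $K\subset\Gamma$, let $W_K$ be the $\sigma$-algebra generated by~$R$ and the restriction of~$x$ to the complement of $R\cap K$. These decrease as $K$ grows, and $W=\bigcap_KW_K$ is a factor of~$Z$.

\step{1}{$W$ is closed.}
This is the relative form of the classical proof that tail triviality implies mixing. Suppose $f$ and~$f'$ are bounded real functions, $\bE(f\mid W)=0$, and $f'$ depends only on~$R$ and finitely many coordinates of~$x$. For each~$K$, the function $f'\circ g$ is $W_K$-measurable for all but finitely many~$g$. For such~$g$,
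\[ \bigl\|\bE\bigl(f\cdot(f'\circ g)\bigm|W\bigr)\bigr\|_2\le\|f'\|_\infty\,\bigl\|\bE(f\mid W_K)\bigr\|_2 . \]
By reverse martingale convergence, the left side tends to~$0$ as $g\to\infty$. In $L^2(Z\times_W Z)$, we have
\[ \bigl\langle f_1\otimes f_2,(f_1'\otimes f_2')\circ g\bigr\rangle=\int\bE\bigl(f_1\cdot(f_1'\circ g)\bigm|W\bigr)\,\bE\bigl(f_2\cdot(f_2'\circ g)\bigm|W\bigr)\,d\mu . \]
So, by density, all matrix coefficients on $L^2(Z\times_W Z)\ominus L^2(W)$ vanish at infinity. This space therefore has no nonzero invariant vector.

\step{2}{$Y\subset W$.}
The two coordinates of $Z\times_W Z$ have the same set~$R$, and agree outside~$R$. So they lie in different pieces of~$\Pa'$ with probability at most $t|K_0|$, and in different pieces of~$\Pa$ with probability less than~$\delta$. Apply Lemma~\ref{Test}.

\step{3}{$Y\subset\mathcal T$.}
Let $f\in L^2(Y)$, and let $K$ be finite. By Step~2, $f$ is $W_K$-measurable. So, on the event $\{K\subset R\}$, which has positive probability, $f(x)$ is almost surely a function of~$R$ and $x|_{\Gamma\smallsetminus K}$. Since $R$ is independent of~$x$, Fubini's Theorem allows us to fix a value of~$R$. Hence $f$ is a function of $x|_{\Gamma\smallsetminus K}$ alone.

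The last assertion of the theorem now follows from Theorem~\ref{Core}.
\end{proof}

\begin{thm}\label{Algebraic}
Let
\begin{itemize}
\item $\Gamma$ act by automorphisms of a compact, metrizable abelian group~$X$, ergodically for Haar measure, and
\item $Y$ be a quasi-rigid factor of~$X$, such as the core of a cocycle.
\end{itemize}
Then there is a closed, invariant subgroup~$X_0$ of~$X$, such that:
\begin{enumerate}
\item $Y$ is a factor of $X/X_0$, and
\item every weakly mixing, invariant probability measure on $X/X_0$ that is sufficiently weak$^*$ close to the point mass at~$0$ is itself a point mass.
\end{enumerate}
\end{thm}

\begin{proof}
Let $X_0$ be the group of translations that fix every element of $L^2(Y)$. It is closed and invariant, and (1) holds. Passing to the quotient, we may assume $X_0=\{0\}$.

Let $\nu$ be a weakly mixing, invariant measure on~$X$. Then $Z=(X\times X,\mu\times\nu)$ is ergodic, and its first coordinate~$W$ is closed, by \ref{Closure}(1). Regard $Z$ as an extension of~$X$ by the map $(x,v)\mapsto x+v$. Translation is continuous on $L^2(X)$, so the hypothesis of Lemma~\ref{Test} holds if $\nu$ is close enough to the point mass at~$0$. Then, for each $f\in L^2(Y)$, we have $f(x+v_1)=f(x+v_2)$ for $(\mu\times\nu\times\nu)$-almost every $(x,v_1,v_2)$. Hence $v_1-v_2\in X_0=\{0\}$ almost surely, so $\nu$ is a point mass.
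\end{proof}

Recall that an element~$v$ of a compact abelian $\Gamma$-group is a \emph{summable homoclinic point} if $\sum_{g\in\Gamma}|\chi(gv)-1|<\infty$ for every character~$\chi$.

\begin{cor}\label{Examples}
An ergodic system~$X$ is almost cocycle superrigid in each of the following cases:
\begin{enumerate}
\item $X$ is a process with trivial tail.
\item $X$ is as in Theorem~\ref{Algebraic}, and its dual group embeds equivariantly in an orthogonal representation of~$\Gamma$ that has no nonzero finite-dimensional subrepresentation.
\item $X$ is as in Theorem~\ref{Algebraic}, and its summable homoclinic points are dense.
\end{enumerate}
\end{cor}

\begin{proof}
Case~(1) is immediate from Theorem~\ref{Tail}. In the other cases, it suffices to show that \ref{Algebraic}(2) fails for every nontrivial quotient $X/X_0$.

In case~(2), take the measure on $X/X_0$ whose Fourier transform is $\chi\mapsto e^{-t\|\chi\|^2}$. It is a factor of a weakly mixing Gaussian action. In case~(3), choose a nonzero summable homoclinic point~$v$ of $X/X_0$, and take the law of $\sum_{g\in R}gv$, where $R$ is a Bernoulli random subset of density~$t$. It is a factor of a Bernoulli shift. In both cases, for $0<t<1$, the measure is weakly mixing and is not a point mass. It tends to the point mass at~$0$ as $t\to0$.
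\end{proof}

\begin{rem}
A Gibbs measure has trivial tail exactly when it is extremal among all Gibbs measures for its specification \cite[Chap.~7]{Ge}. Determinantal measures on countable sets also have trivial tail \cite[\S7]{Ly}. So \ref{Examples}(1) applies to all such measures that are $\Gamma$-invariant, whether or not they are factors of a Bernoulli shift. For circle-valued cocycles, the question of superrigidity of algebraic actions was raised by Jiang \cite{Ji}.
\end{rem}

\begin{rem}\label{FiniteNeeded}
The finite group cannot be omitted, even in \ref{Examples}(1). This is shown by a familiar quotient of a Bernoulli shift (cf.\ \cite{Po,F2}). Let $F$ be a nontrivial finite group, and let $X=F\backslash F^\Gamma$. The process $(x_g^{-1}x_{gs})_{g\in\Gamma,\,s\in S}$ generates~$X$, and has trivial tail. The extension $F^\Gamma\to X$ is given by a cocycle into~$F$. This cocycle is not cohomologous to a homomorphism, because $F^\Gamma$ has no nontrivial finite factor.
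\end{rem}

The finite group does no harm in the usual application to orbit equivalence (cf.\ \cite{Po,F2}).

\begin{cor}\label{OE}
Let
\begin{itemize}
\item $X$ be a free, ergodic $\Gamma$-system with no nontrivial quasi-rigid factor, such as a free process with trivial tail, and
\item $X'$ be a free, ergodic, probability-preserving action of a countable group~$\Lambda$ that is stably orbit equivalent to~$X$.
\end{itemize}
Then there are a finite-index subgroup~$\Lambda_0$ of~$\Lambda$, finite normal subgroups $\Gamma_0\lhd\Gamma$ and $F\lhd\Lambda_0$, and an isomorphism $\Gamma/\Gamma_0\cong\Lambda_0/F$, such that:
\begin{enumerate}
\item $X'$ is induced from a $\Lambda_0$-space~$X'_0$, and
\item the actions on $X/\Gamma_0$ and $X'_0/F$ are conjugate.
\end{enumerate}
\end{cor}

\begin{proof}
There is a cocycle $\alpha\colon\Gamma\times X\to\Lambda$, such that the action of~$\Gamma$ on $X\times\Lambda$ has a fundamental domain of finite measure, and the quotient $\Lambda$-space is~$X'$ \cite[\S3]{F1}. By Corollary~\ref{Dichotomy}, we may assume $\alpha$ takes values in $N(F)$ and induces a homomorphism $\pi\colon\Gamma\to N(F)/F$. Let $\Gamma_0=\ker\pi$, and let $\Lambda_0$ be the preimage of $\pi(\Gamma)$ in $N(F)$.

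The group~$\Gamma_0$ preserves the set $X\times F$, which has finite measure, so $\Gamma_0$ is finite. The sets $X\times\Lambda_0\lambda$, for $\lambda\in\Lambda_0\backslash\Lambda$, are disjoint and $\Gamma$-invariant, and all have the same positive covolume. So $\Lambda_0$ has finite index, and $X'$ is induced from $X_0'=\Gamma\backslash(X\times\Lambda_0)$. Finally, $X_0'/F=\Gamma\backslash\bigl(X\times\pi(\Gamma)\bigr)\cong X/\Gamma_0$.
\end{proof}

Lastly, the results of \cite{FMW} remove the ergodicity assumption.

\begin{cor}\label{NonErg}
Let $\alpha$ be a cocycle from a system~$X$ to~$\Lambda$, and assume that almost every ergodic component of~$X$ has no nontrivial quasi-rigid factor. Then $X$ is, modulo null sets, a countable disjoint union of invariant sets, on each of which $\alpha$ is cohomologous to a homomorphism modulo a finite group.
\end{cor}

\begin{proof}
By Corollary~\ref{Dichotomy}, on almost every component~$\omega$, the cocycle is cohomologous to one that takes values in the normalizer of a finite group~$F_\omega$ and induces a homomorphism $\pi_\omega\colon\Gamma\to N(F_\omega)/F_\omega$. Under this hypothesis, \cite[Cor.~3.14]{FMW} provides a single Borel cocycle, cohomologous to~$\alpha$, that has this form on almost every component, with $F_\omega$ depending measurably on~$\omega$. Since $\Gamma$ is finitely generated, there are only countably many pairs $(F_\omega,\pi_\omega)$.
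\end{proof}

\end{document}
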